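\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}

\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{ex*}{Example}

\title[Rational isotropy in families and on quotient singularities]
{Rationally isotropic projective homogeneous schemes are locally isotropic
in families and on quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a scheme of parabolic subgroups of a reductive group over a
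semilocal ring $R$. We pass from a rational section of $X$ to a regular one
for several classes of non-regular rings. If $R$ is ind-smooth over an
arbitrary ring, a fibrewise rational section suffices. If $R$ is a domain
ind-smooth over a Pr\"ufer domain, any rational section suffices. The same
holds on complex varieties with isolated or toric quotient singularities,
under a coprimality condition that is needed at every prime.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is the theorem below, in which the ring $R$ need not be regular.

\begin{thm}\label{thm:main}
Let $R$ be a semilocal ring, $G$ be a reductive $R$-group scheme, and $X$ be
the scheme of parabolic subgroups of $G$ of a fixed type. If $R$ is a domain,
let $K$ be its fraction field and $n(X)$ be the greatest common divisor of the
ranks of the finite free $R$-algebras $B$ with $X(B)\ne\emptyset$. Then
$X(R)\ne\emptyset$ in each of the following cases.
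\begin{enumerate}
\item[(a)] $R$ is ind-smooth over an arbitrary ring $A$, and
$X(R[1/\varphi])\ne\emptyset$ for some $\varphi\in R$ that is nonzero in
$R_\mm/(\mm\cap A)R_\mm$ for every maximal ideal $\mm$.
\item[(b)] $R$ is a domain ind-smooth over a Pr\"ufer domain, and
$X(K)\ne\emptyset$.
\item[(c)] $R$ is a semilocalization of an affine variety $S$ with quotient
singularities over a field $k$, the orders of the local groups are prime to
$n(X)$, $X(K)\ne\emptyset$, and $X$ has a point over the residue field of each
singular point of $\Spec R$.
\end{enumerate}
The last condition in {\rm(c)} follows from the others if $X$ is a quadric,
or if $k$ is algebraically closed and $S$ is toric or has isolated
singularities.
\end{thm}

Rings are commutative and are not assumed noetherian. \emph{Ind-smooth} means a
filtered colimit of smooth algebras. A \emph{variety with quotient
singularities} is the coarse space of a connected smooth separated
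Deligne--Mumford stack of finite type over $k$ with trivial generic stabilizer;
the \emph{local groups} are the geometric stabilizers. This covers quotients
of smooth affine varieties by finite groups, including wild ones. In
characteristic zero it covers all varieties that are such quotients \'etale
locally \cite[Prop.~2.8]{Vi}.

The number $n(X)$ divides $2$ for a quadric. In general it divides
$|\Aut\Phi|$, where $\Phi$ is the root system of $G$. Indeed, $G^{ad}$ has a
maximal torus \cite[Exp.~XIV, 3.20]{SGA}, which splits over an
$\Aut\Phi$-torsor. So for exceptional groups local groups of order prime to
$210$ are always allowed. An example at the end of the paper shows that the
coprimality cannot be dropped at any prime.

For regular local rings the implication
$X(K)\ne\emptyset\Rightarrow X(R)\ne\emptyset$ is a conjecture of
Colliot-Th\'el\`ene and Panin. Panin and Petrov \cite{PP} proved it for most
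exceptional varieties ${}_\xi(G/P)$ over rings containing an infinite field of
characteristic $\ne2$. For quadrics see \cite{Pa,PG,Tu}, and for Borel
subgroups see \cite{Ce,Li}. Pr\"ufer bases were considered for the
Grothendieck--Serre conjecture in \cite{GL}. By Popescu's theorem \cite{Po},
case (b) includes the regular local rings that contain a field or are
unramified. Thus it contains the theorem of \cite{PP} together with the cases
of $E_7$ and $E_8$ excluded there. Our concern, however, is with non-regular
rings. We do not treat general ramified regular rings, and we do not know
whether the last condition in (c) is always redundant.

\section{Descent of isotropy over semilocal rings}

We keep $R$, $G$ and $X$ as in Theorem~\ref{thm:main}. The scheme $X$ is smooth
and projective over $R$ \cite[Exp.~XXVI, 3.6]{SGA}, and we fix a projective
embedding. We write $\rad R$ for the Jacobson radical and $\kappa(\pp)$ for the
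residue field at a prime $\pp$. We often use that a proper $R$-scheme with
finite (resp.\ empty) closed fibres is finite (resp.\ empty).

Let $n_\pp(X)$ be the greatest common divisor of the degrees
$[\Frac B:\kappa(\pp)]$, where $B\supset R/\pp$ runs over the domains finite
over $R$ with $X(B)\ne\emptyset$. If $Z$ is a finite $R$-scheme admitting an
$R$-morphism to $X$, then $n_\pp(X)$ divides the degree of every point of the
fibre $Z_\pp$. Hence it divides the degree of every closed subscheme of
$Z_\pp$.

For quadrics one descends isotropy by Springer's theorem over semilocal rings
\cite{GN}. The following statement takes its place. The covers in it need not
be flat, which is essential for quotient singularities.

\begin{thm}\label{thm:crit}
Assume that $X(\kappa(\pp))\ne\emptyset$ and $n_\pp(X)=1$ for every prime
$\pp$ of $R$. Then $X(R)\ne\emptyset$.
\end{thm}

\begin{lem}\label{lem:lift}
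Let $A$ be a semilocal $R$-algebra with $X(A)\ne\emptyset$. Then
$X(A)\to X(A/I)$ is surjective for every ideal $I$. If $A$ is an infinite
field, any finite set of closed points of $X_A$ lies in an open subscheme
isomorphic to an affine space.
\end{lem}
\begin{proof}
Take $P\in X(A)$ and an opposite parabolic subgroup, and let $U$, $U^-$ be
their unipotent radicals. As schemes these are vector bundles, and
$$
X(A')=U(A')\,U^-(A')\cdot P
$$
for every semilocal $A$-algebra $A'$ \cite[Exp.~XXVI, 2.5, 4.3.5, 5.2]{SGA}.
This gives the first claim. Over a field the orbit $U^-\cdot P$ is an open
affine space. By the same formula, for a geometric point $x$ the condition
$x\in uU^-\cdot P$ holds for $u$ in a dense open subset of $U$. Since $U(A)$
is dense, one $u$ serves for finitely many $x$.
\end{proof}

\begin{lem}\label{lem:patch}
Let $A$ be a semilocal $R$-algebra.
\begin{enumerate}
\item If $X(A/I)$ and $X(A/J)$ are nonempty, then so is $X(A/IJ)$.
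\item Let $D\subset A$ be a subalgebra containing an ideal $I$ of $A$. If
$X(A)$ and $X(D/I)$ are nonempty, then so is $X(D)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $A_1\to A_0$ is surjective, then
$X(A_1\times_{A_0}A_2)=X(A_1)\times_{X(A_0)}X(A_2)$ by \cite[Thm.~5.1]{Fe}.
By Lemma~\ref{lem:lift} this set is nonempty when $A_1$ is semilocal and both
$X(A_i)$, $i=1,2$, are nonempty. Apply this to $D=A\times_{A/I}D/I$ and to
$A/(I\cap J)=A/I\times_{A/(I+J)}A/J$. A point over $A/(I\cap J)$ lifts to
$A/IJ$, because $X$ is smooth and $(I\cap J)^2\subset IJ$.
\end{proof}

In the next two lemmas $R$ is a domain and $0\ne f\in\rad R$. Consider a
finite $R$-algebra $B$ with a decomposition of $R$-algebras
$B/fB=R/fR\times\bar B$. Let $B'$ and $B''$ be the semilocalizations of $B$ at
the maximal ideals of the first and of the second factor. We say that $B$ is
\emph{split along $f$} if $B'$ is flat over $R$. Then $B'$ is faithfully flat,
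and for all $m\ge1$
$$
B'/f^mB'=R/f^mR,\qquad B/f^mB=R/f^mR\times B''/f^mB''.
$$

The first lemma is a variant of \cite[Lemma~7.2]{OP}.

\begin{lem}\label{lem:cover}
If $X(R/fR)\ne\emptyset$, there is an algebra $B$ split along $f$ with
$X(B)\ne\emptyset$.
\end{lem}
\begin{proof}
Let $x\in X(R/fR)$, and let $n$ be the relative dimension of $X$. Choose
homogeneous coordinates $\xi$ of $x$ and a linear form $l$ over $R$ with
$l(\xi)=1$. There are forms $s_1,\dots,s_n$ over $R$ which on each closed
fibre $X_\mm$ give local parameters at $x_\mm$ and have finitely many common
zeros. Indeed, choose them successively. In large degree we may prescribe the
$1$-jets of $s_i$ at the points $x_\mm$, and also require $s_i$ to be nonzero
at one further point of each positive-dimensional component of
$X_\mm\cap\{s_1=\dots=s_{i-1}=0\}$.

Lift $s_i(\xi)$ to $c_i\in\rad R$ and replace $s_i$ by
$s_i-c_il^{\deg s_i}$. This changes nothing on the closed fibres, and now
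$s_i(\xi)=0$. The zero scheme of the $s_i$ in $X$ is finite over $R$, say
$\Spec B$, and it is \'etale at the points $x_\mm$. So $x$ is an open and
closed subscheme of $\Spec B/fB$.
\end{proof}

Let $Y$ be an $R$-scheme and $\Omega\subset Y$ be an open subscheme. For
$y\in Y(A)$ let $J(y)\subset A$ be the inverse image of the ideal of
$Y\setminus\Omega$. We say that $y$ has \emph{order $\le e$} if
$f^e\in J(y)$. Thus $y$ has finite order if and only if it maps
$\Spec A[1/f]$ into $\Omega$. If $f\in\rad A$, then having order $\le e$
depends only on $y$ modulo $f^{e+1}$, since $1+fA$ consists of units.

The next lemma is the main step. Its use of Nakayama's lemma is familiar from
the presentation lemmas of Lindel and Gabber, and the approximation along a
polar divisor is close in spirit to \cite{Ba}.

\begin{lem}\label{lem:desc}
Assume that every point of $Y$ over a semilocal ring factors through an affine
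open subscheme of finite type over $R$, and that
$\Omega\cong\Aff^n_{R[1/f]}$. Let $B$ be split along $f$, and let $y\in Y(B)$
have finite order over $B''$. Then for every $m\ge1$ the image of $y$ in
$Y(B'/f^mB')=Y(R/f^mR)$ lifts to $Y(R)$.
\end{lem}
\begin{proof}
There is $\psi\in B$, invertible in $B''$, such that $y$ maps $\Spec B[1/h]$
into $\Omega$ for $h=f\psi$. Let $\mathfrak a$ be the kernel of $B\to R/fR$.
All maximal ideals containing $\psi\mathfrak a$ belong to the first factor, so
$B/(\psi\mathfrak a)^N=B'/h^NB'$. This ring is therefore finite over $R$, and
modulo $f$ it is a quotient of $R$. By Nakayama's lemma
\begin{equation}\label{eq:nak}
B'=R+h^NB'\qquad\text{for all }N\ge1.
\end{equation}
Take $g\in R$ with $g\equiv h\pmod{h^2B'}$. Then $gB'=hB'$, since
$h\in\rad B'$. If $g=0$, then $B'=R$ by \eqref{eq:nak}, and we are done.
Otherwise $g$ is a nonzerodivisor in $B'$. Faithful flatness gives $g\in fR$
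and $R[1/g]\cap B'=R$.

Let $a\in B'[1/g]^n$ be the coordinates of $y$ in $\Omega$. Choose an affine
open $W\subset Y$ of finite type containing the image of $\Spec B'$, and
generators $w_1,\dots,w_r$ of the $R$-algebra $\OO(W)$. The preimage of $W$ in
$\Aff^n_{B'[1/g]}$ is an open set containing the section $a$. So it contains a
principal open set $\{\rho\ne0\}$ with $\rho(a)=1$. On this set write
$w_i=F_i/\rho^j$, where the $F_i$ are polynomials over $B'[1/g]$. Note that
$F_i(a)=w_i(y)\in B'$. For $N$ large, Taylor expansion gives
$$
\rho(b)-1\in g^mB',\qquad F_i(b)-F_i(a)\in g^mB'
\qquad\text{for all }b\in a+g^N(B')^n.
$$
By \eqref{eq:nak} we can take such a $b$ in $R[1/g]^n$. It defines a point
$y_0\in\Omega(R[1/g])$.

Since $\rho(b)$ is a unit of $B'$, the point $y_0$ lies in $W$ over
$B'[1/g]$, hence over $R[1/g]$. Moreover, $w_i(y_0)\in w_i(y)+g^mB'$.
Therefore $w_i(y_0)\in R[1/g]\cap B'=R$, and $y_0$ extends to the required
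point of $W(R)$.
\end{proof}

Now consider the following condition:
\begin{equation}\label{eq:min}\tag{*}
\begin{gathered}
R\text{ is a domain but not a field},\quad X(K)\ne\emptyset,\\
X(R/I)\ne\emptyset\text{ for every ideal }I\ne0.
\end{gathered}
\end{equation}
It implies that $K$ is infinite and $\rad R\ne0$.

\begin{lem}\label{lem:deform}
Assume \eqref{eq:min}. Let $D$ be a finite free $R[u_1,\dots,u_r]$-algebra,
and write $D_a$ for its specialization at $u=a$. Suppose that
$X(D_a)\ne\emptyset$ for some $a\in R^r$. Let $b\in R^r$, $0\ne c\in R$ and
$\bar\tau\in X(D_b/cD_b)$. Then there are $b'\in R^r$ with
$b'\equiv b\pmod c$ and $\tau\in X(D_{b'})$ lifting $\bar\tau$.
\end{lem}
\begin{proof}
Let $Y$ be the Weil restriction of $X_D$ to $\Aff^r_R$
\cite[7.6, Thm.~4]{BLR}, regarded as an $R$-scheme. Thus
$$
Y(A)=\{(u,\tau):u\in A^r,\ \tau\in X(D_u)\}.
$$
If $A$ is semilocal, so is $D_u$, and $\tau$ factors through an affine open
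subscheme of $X$. Its Weil restriction is an affine open subscheme of $Y$ of
finite type, as required in Lemma~\ref{lem:desc}. If moreover
$X(A)\ne\emptyset$, then every map $Y(A)\to Y(A/I)$ is surjective: lift $u$,
and then lift $\tau$ by Lemma~\ref{lem:lift}.

Fix $z=(a,\tau_a)\in Y(R)$. By Lemma~\ref{lem:lift} the generic fibre of
$\tau_a$ lies in an open affine space in $X_K$. Spreading out, we find a
nonzero $f\in c\cdot\rad R$ and an open affine space in $X_{R[1/f]}$
containing the image of $\Spec D_a[1/f]$. Its Weil restriction is an open
affine space $\Omega\subset Y_{R[1/f]}$. The point $z$ has order $\le e$ for
some $e$. Put $m=e+1$.

Since $X(R/f^mR)\ne\emptyset$, the point $(b,\bar\tau)\in Y(R/cR)$ lifts to
some $z'\in Y(R/f^mR)$. Take $B$ as in Lemma~\ref{lem:cover}. The pair
$$
(z',z)\in Y(R/f^mR)\times Y(B''/f^mB'')=Y(B/f^mB)
$$
lifts to some $y\in Y(B)$. Over $B''$ this point agrees with $z$ modulo
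$f^{e+1}$, so it has order $\le e$. By Lemma~\ref{lem:desc}, $z'$ lifts to
$Y(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Suppose that $X(R)=\emptyset$. Since $X$ is finitely presented, Zorn's lemma
gives an ideal $\pp$ maximal with the property $X(R/\pp)=\emptyset$. It is
prime by Lemma~\ref{lem:patch}(1). Replace $R$ by $R/\pp$. Then
\eqref{eq:min} holds, $n_{(0)}(X)=1$, and still $X(R)=\emptyset$.

Call a monic polynomial $p\in R[t]$ of degree $d\ge1$ \emph{good} if
$p\equiv t^d\pmod{\rad R}$ and $X(R[t]/(p))\ne\emptyset$.

{\it Claim.} Let $B\supset R$ be a finite domain with $X(B)\ne\emptyset$, and
$d=[\Frac B:K]$. Then there is a good polynomial of degree $d$.

Choose $\beta_1,\dots,\beta_s\in B$ generating $\Frac B$ over $K$, with
$\beta_i$ of degree $d_i\ge2$ over $K(\beta_1,\dots,\beta_{i-1})$. Then
$\beta_i^{d_i}=q_i(\beta_1,\dots,\beta_i)$, where $q_i$ is a $K$-linear
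combination of the monomials $t_1^{e_1}\cdots t_i^{e_i}$ with $e_j<d_j$.
Multiplying $\beta_1,\beta_2,\dots$ in turn by nonzero elements of $R$, we
make all coefficients lie in $R$. Replace these coefficients by independent
variables $u$, and set
$$
D=R[u][t_1,\dots,t_s]/(t_1^{d_1}-q_1,\dots,t_s^{d_s}-q_s).
$$
This algebra is free of rank $d$ over $R[u]$. For the original coefficients
$a$ we have $cB\subset D_a\subset B$ with some nonzero $c\in R$. Since
$D_a/cB$ is an $R/cR$-algebra, Lemma~\ref{lem:patch}(2) gives
$X(D_a)\ne\emptyset$. In particular $s\ge1$.

Let $b$ be the value of $u$ for which $q_1=0$ and $q_i=t_{i-1}$ for $i>1$.
Then $D_b=R[t_s]/(t_s^d)$. By Lemma~\ref{lem:deform} there is
$b'\equiv b\pmod{\rad R}$ with $X(D_{b'})\ne\emptyset$. By Nakayama's lemma
$1,t_s,\dots,t_s^{d-1}$ is a basis of $D_{b'}$. So the characteristic
polynomial of $t_s$ is good, and the Claim follows.

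Products of good polynomials are good by Lemma~\ref{lem:patch}(1). As
$n_{(0)}(X)=1$, there are good polynomials $p$ and $q$ of consecutive degrees
$d$ and $d+1$. Fix $\tau_p\in X(R[t]/(p))$. As in the proof of
Lemma~\ref{lem:deform}, choose $0\ne f\in\rad R$ and an open affine space
$\Omega\subset X_{R[1/f]}$ such that $\tau_p$ has order $\le e$ for some $e$.
Put $m=e+1$ and take $x\in X(R/f^mR)$. Since $p(1)$ is a unit,
$$
R[t]/\bigl((t-1)p\bigr)=R\times R[t]/(p),
$$
and $(x,\tau_p)$ is a point of $X$ over this ring modulo $f^m$.

Apply Lemma~\ref{lem:deform} to the universal monic polynomial of degree
$d+1$, with $a=q$, $b=(t-1)p$ and $c=f^m$. We obtain a finite free algebra $B$
with
$$
B/f^mB=R/f^mR\times R[t]/(p,f^m)
$$
and a point $\tau\in X(B)$ lifting $(x,\tau_p)$. Thus $B$ is split along $f$,
and $\tau$ has order $\le e$ over $B''$. Lemma~\ref{lem:desc} gives
$X(R)\ne\emptyset$, a contradiction.
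\end{proof}

Over a field the next statement is the Lang--Nishimura lemma. The contraction
used in its proof is that of \cite[6.7]{BLR}.

\begin{thm}\label{thm:spec}
Let $C$ be a smooth $R$-algebra and $s$ be a section of $\Spec C\to\Spec R$.
Let $\varphi\in C$ be nonzero in the local ring of the fibre at $s(\mm)$, for
every maximal ideal $\mm$ of $R$. Then $X(C[1/\varphi])\ne\emptyset$ implies
$X(R)\ne\emptyset$.
\end{thm}
\begin{proof}
All the data descend to the semilocalization of a finitely generated subring
of $R$ at the contractions of the ideals $\mm$. So we may assume that $R$ is
noetherian and $\Spec R$ is connected. After shrinking $\Spec C$ around $s$,
there are \'etale coordinates $y_1,\dots,y_e$ vanishing on $s$. For each $\mm$
the function $\varphi$ expands into a nonzero series in $\kappa(\mm)[[y]]$.
Only finitely many monomials of this series are minimal for divisibility.
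Choose weights $N_i>0$ that separate these monomials, for all $\mm$. Then the
substitution $y_i=t^{N_i}$ keeps all the series nonzero.

Pulling back along this substitution gives an affine scheme $V$, \'etale over
$\Aff^1_R$, with a section $s$. Its affine open subscheme
$V^\circ=\{\varphi\ne0\}$ maps to $X$. By Zariski's main theorem $V$ is open
in a scheme $\bar V$ finite over $\PP^1_R$. For a prime $\pp$ let $E_\pp$ be
the unique irreducible component of $\bar V_\pp$ through $s(\pp)$. By
construction $V^\circ$ meets $E_\mm$ for every maximal $\mm$.

The section $s$ is an effective Cartier divisor on $\bar V$. The maps
$$
H^1(\bar V,\OO((N-1)s))\to H^1(\bar V,\OO(Ns))
$$
are surjections of finite $R$-modules, so they are bijective for large $N$.
For such $N$ a generator of $\OO(Ns)|_s\cong R$ lifts to a global section.
Together with the canonical section it defines a morphism
$\pi\colon\bar V\to\PP^1_R$ with $\pi^{-1}(\infty)=Ns$. This morphism has
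degree $N$ on each $E_\pp$ and contracts the other components of the fibres.

The closed set $F=\pi(\bar V\setminus V^\circ)$ has finite closed fibres, so
it is finite over $R$. Hence $V^\circ$ meets every $E_\pp$. As $X$ is proper
and $s(\pp)$ is a smooth rational point of $E_\pp$, we get
$X(\kappa(\pp))\ne\emptyset$ for all $\pp$.

For every large $r$ there is a monic polynomial $q$ of degree $r$ over $R$
whose zero scheme misses $F$: choose it over each $\kappa(\mm)$ and lift. The
scheme $Z=\pi^{-1}(\{q=0\})$ is proper over $R$ and closed in $V^\circ$, hence
finite. It is cut out by one equation in a smooth relative curve, so it is
flat. Its rank is $Nr$. Thus $n_\pp(X)$ divides $Nr$ for all large $N$ and
$r$, and Theorem~\ref{thm:crit} applies.
\end{proof}

\begin{cor*}
For any semilocal ring $R$, $X(R((t)))\ne\emptyset$ implies
$X(R)\ne\emptyset$.
\end{cor*}
\begin{proof}
Let $R\{t\}$ be the henselization of $R[t]$ along $t$. For a smooth
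quasi-projective scheme the points over $R\{t\}[1/t]$ are dense among the
points over $R((t))$ \cite[Prop.~5.4.21]{GR}. So $X(C[1/t])\ne\emptyset$ for
an \'etale $R[t]$-algebra $C$ with $C/tC=R$. Apply Theorem~\ref{thm:spec}.
\end{proof}

\section{Proof of the Main Theorem}

For case (c) we need a finite cover of controlled degree that factors through
a smooth variety. We adapt the construction of Kresch and Vistoli \cite{KV}.

\begin{lem}\label{lem:quot}
Let $R$ be a semilocalization of an affine variety $S$ with quotient
singularities, and $N$ be the least common multiple of the orders of the local
groups. Let $n\ge1$ be prime to $N$. There are a smooth quasi-projective
variety $U$, a dominant morphism $U\to S$, and a closed subscheme
$Z\subset U_R$ finite over $R$, such that every fibre $Z_\pp$ has a closed
subscheme of positive degree prime to $n$.
\end{lem}
\begin{proof}
Let $\mathcal S$ be the stack. Being smooth with trivial generic stabilizer,
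it carries a vector bundle $\mathcal E$ on whose fibres all stabilizers act
faithfully \cite[Lemma~2.12, Thm.~2.18]{EHKV}. They then act faithfully on the
fibres of $\mathcal P=\PP(\mathcal E\oplus\OO)$. Let $r$ be the rank of
$\mathcal E$ and $P$ be the coarse space of $\mathcal P$.

\'Etale locally on $S$ we have $\mathcal S=[W/\Gamma]$, with $W$ affine and
$\Gamma$ a local group \cite[Lemma~2.2.3]{AV}, and $P=\mathcal P_W/\Gamma$.
Near any orbit, the product of the conjugates of a generator of $\OO(1)$ is an
invariant generator of $\OO(|\Gamma|)$. So $\OO(N)$ descends to a line bundle
$L$ on $P$. It is relatively ample, because $\mathcal P_W\to\mathcal P_W/\Gamma$
is finite and surjective. Thus $P$ is a projective $S$-scheme with irreducible
fibres of dimension $r$. The locus $U\subset\mathcal P$ of points with trivial
stabilizer is an open subscheme of $P$. It is smooth over $k$ and dense in
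every fibre.

Choose successively sections $s_i$ of $L^{j_i}$ on $P_R$, $1\le i\le r$, with
$j_i$ large and prime to $n$. At each step let $s_i$ be nonzero at one point
of each component of the common zero set of $s_1,\dots,s_{i-1}$, both in the
closed fibres of $P_R$ and in those of $P_R\setminus U_R$. The latter fibres
have dimension less than $r$. Hence the zero scheme $Z$ of $s_1,\dots,s_r$ is
finite over $R$ and lies in $U_R$. By B\'ezout's theorem the geometric fibres
of $Z\to\mathcal S_R$ have length $d=N^rj_1\cdots j_r$.

Let $\mathcal G$ be the reduced fibre of $\mathcal S$ over $\pp$, and $\Gamma$
be its local group. It is a gerbe over a finite purely inseparable extension
$\kappa'$ of $\kappa(\pp)$. If the characteristic does not divide $N$, then
taking invariants is exact and $\kappa'=\kappa(\pp)$. So in all cases
$[\kappa':\kappa(\pp)]$ is prime to $n$. The closed subscheme
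$Z\times_{\mathcal S}\mathcal G$ of $Z_\pp$ has degree
$[\kappa':\kappa(\pp)]\,d/|\Gamma|$, which is prime to $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to the adjoint group does not change $X$, so we assume that $G$ is
adjoint.

(a) We equate two pullbacks of $G$ near the diagonal, a device that goes back
to \cite{OP}. The group, the type, the element $\varphi$ and the given point
descend to a smooth $A$-algebra $R_0$ with a map $R_0\to R$. Over
$R\otimes_AR_0$ let $G_1$ be the group coming from $R$ and $G_2$ be the group
coming from $R_0$. The scheme of isomorphisms $G_2\to G_1$ is smooth and
affine \cite[Exp.~XXIV, 1.9]{SGA}. The isomorphisms matching the two types
form an open and closed subscheme $\Spec C$. So $C$ is a smooth $R$-algebra.
The multiplication $R\otimes_AR_0\to R$ and the identity of $G$ give a section
$s$.

Over $C[1/(1\otimes\varphi)]$ the group $G_2$, hence also $G_1$, has a
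parabolic subgroup of the given type. Let $\mm$ be a maximal ideal of $R$,
with contractions $\nn\subset R_0$ and $\pp\subset A$. By assumption $\varphi$
is nonzero in $(R_0)_\nn/\pp(R_0)_\nn$. The local ring of the fibre of
$\Spec C$ at $s(\mm)$ is faithfully flat over this ring, so $1\otimes\varphi$
is nonzero there too. Now apply Theorem~\ref{thm:spec}.

(b) Let $A$ be the Pr\"ufer domain. A smooth $A$-algebra is a finite product
of normal domains. So $X$ descends to a smooth $A$-domain $R_0$, with a map
$R_0\to R$, such that $X(\Frac R_0)\ne\emptyset$. Let $\nn_i$ be the
contractions of the maximal ideals of $R$. Let $\qq_i\subset\nn_i$ be the
generic point of the component through $\nn_i$ of the fibre of
$\Spec R_0\to\Spec A$.

Each $(R_0)_{\qq_i}$ is a localization of an \'etale algebra over a Gauss
valuation ring $A_\pp[y]_{\pp A_\pp[y]}$, so it is a valuation ring. Hence
finitely generated ideals are principal in the semilocalization of $R_0$ at
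the $\qq_i$. As $X$ is projective, the rational point extends to this ring,
and so to $R_0[1/\varphi]$ for some $\varphi$ outside all $\qq_i$. Apply (a)
to the semilocalization of $R_0$ at the $\nn_i$, which maps to $R$.

(c) Take $U$ and $Z$ from Lemma~\ref{lem:quot} with $n=n(X)$. The semilocal
ring of $U$ at the closed points of $Z$ is a domain that contains $R$ and is
ind-smooth over $k$. By (b), $X$ has a point over it. So $Z$ admits an
$R$-morphism to $X$, and every $n_\pp(X)$ is prime to $n(X)$. But $n_\pp(X)$
divides $n(X)$, whence $n_\pp(X)=1$.

If $R_\pp$ is regular, then $X(K)\ne\emptyset$ implies
$X(\kappa(\pp))\ne\emptyset$: apply the valuative criterion successively along
a regular system of parameters. At the other primes this holds by assumption.
Theorem~\ref{thm:crit} gives $X(R)\ne\emptyset$.

It remains to check the last assertion of the theorem. For a quadric it
follows from $n_\pp(X)=1$ and Springer's theorem over $\kappa(\pp)$. Let $k$
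be algebraically closed. Isolated singular points have residue field $k$, so
$X$ has points there. If $S$ is toric, the closure of the orbit containing
$\pp$ is reached from $S$ by a chain of normal orbit closures, each a divisor
in the preceding one. By the valuative criterion $X$ has a point over the
function field of this orbit. The orbit is smooth, so
$X(\kappa(\pp))\ne\emptyset$ as above.
\end{proof}

\begin{ex*}
Let $\ell$ be any prime. We construct a semilocal ring $R$ of a complex
variety with isolated quotient singularities of order $\ell$, and a
Severi--Brauer scheme $X$ of degree $\ell$, such that $X(K)\ne\emptyset$ and
$X(R)=\emptyset$. Here $n(X)$ divides $\ell$, so the coprimality in (c) fails
only at $\ell$.

Let $U\subset\SL_\ell^{\,\ell}$ be given by $g_0g_1\cdots g_{\ell-1}=1$, with
the automorphism $\sigma(g_i)=g_{i+1}$, indices being taken modulo $\ell$.
Since $U\cong\SL_\ell^{\,\ell-1}$, the ring $\mathbb C[U]$ is factorial and
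its units are constant. Let $\zeta$ be a primitive $\ell$-th root of unity.
The points $u_0=(1,\dots,1)$ and $u_1=(\zeta,\dots,\zeta)$ are fixed. They are
isolated fixed points, because the tangent space $\{(x_i):\sum x_i=0\}$ has no
nonzero invariants. Let $R'$ be the semilocal ring of $U$ at $u_0,u_1$, and
$R=(R')^\sigma$.

The semilinear map $\theta(v)=g_0\sigma(v)$ of $(R')^\ell$ satisfies
$\theta^\ell=1$. Conjugation by $\theta$ acts trivially on $M_\ell(R')$ modulo
both maximal ideals, so averaging the matrix units gives an invariant basis.
The invariants therefore form an Azumaya $R$-algebra which becomes
$M_\ell(R')$ over $R'$. Let $X$ be its Severi--Brauer scheme. By Hilbert's
Theorem~90, $\theta$ has a nonzero fixed vector over $\Frac R'$, so
$X(K)\ne\emptyset$.

A point of $X(R)$ would give a unimodular vector $v$ with $\theta(v)=cv$,
where $c\in(R')^\times$ has norm $1$. Evaluation gives $c(u_0)=1$ and
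$c(u_1)=\zeta$. Write $c=\sigma(w)/w$ with $w\in\mathbb C[U]$. Factor
$w=w_1w_2$, where $w_1$ collects the prime factors vanishing at $u_0$ or
$u_1$. Since $c$ is a unit of $R'$, the functions $w_1$ and $\sigma(w_1)$ have
the same divisor, so their ratio is constant. The ratio $\sigma(w_2)/w_2$
equals $1$ at both fixed points. Thus $c(u_0)=c(u_1)$, a contradiction.
\end{ex*}

\end{document}
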